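# The transverse exponent of non-solvable quantum spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the spin-1/2 XX chain perturbed by any weak, short range $S^3S^3$ interaction, we prove that the ground state correlation $\langle S^+_0S^-_\ell\rangle$ is asymptotic to $\mathcal A\,\ell^{-1/(2K)}$ with $\mathcal A>0$. Here $K$ is the parameter that governs the other exponents and the susceptibility. Earlier proofs of the Luttinger liquid relations did not reach this correlation, because it contains a Jordan–Wigner string. We also obtain the asymptotics for a string of arbitrary angle.

## 1 Introduction and Main results

A gapless spin chain with conserved magnetization is expected to be a Luttinger liquid: its exponents vary with the Hamiltonian, but each is a universal function of one parameter $K$. This picture is due to Luther and Peschel [1] and Haldane [2]. At weak coupling, the slowest decay it predicts is that of the transverse spin correlation, with exponent $1/(2K)$. For hard-core bosons, this correlation is the one-body density matrix.

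For weakly interacting non-solvable chains, Benfatto and Mastropietro [3] proved the predicted formulas for the fermion, density, pair and mass exponents, and the relation $\kappa=K/(\pi v_s)$ between susceptibility and sound velocity. Later work treated the Drude weight [4, 5], fermions with spin [6] and the dynamical response [7]. These results concern local polynomials in the fermion fields. The transverse correlation is a polynomial whose degree grows with the distance.

Its asymptotics is known for the free chain, where it is a Toeplitz determinant [8, 9]. For the solvable XXZ chain there are form factor derivations [10] and rigorous power law bounds [11]. The analogous correlations of free dimers were computed by Dubédat [12], and a macroscopically smeared version was treated for interacting dimers in [13]. To our knowledge the transverse exponent had not been established for a non-solvable chain.

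We consider the model of [3],
$$H=-\sum_x(S^1_xS^1_{x+1}+S^2_xS^2_{x+1})-h\sum_xS^3_x+\lambda\sum_{x,y}v(x-y)S^3_xS^3_y,\tag{1}$$
with $v$ real, even and exponentially decaying. As in [3], the Jordan–Wigner fermions $a^\pm_x$ have periodic boundary conditions, and $\langle\cdot\rangle$ is the infinite volume, zero temperature limit of the Gibbs state. We fix the interacting Fermi momentum $p_F\in(0,\pi)$, so that $h=-\cos p_F+O(\lambda)$. Put $\rho=\langle a^+_0a^-_0\rangle$ and
$$N_\ell=\sum_{0<x<\ell}a^+_xa^-_x,\qquad F_\ell(s)=\langle a^+_0e^{sN_\ell}a^-_\ell\rangle .\tag{2}$$
Then $\langle S^+_0S^-_\ell\rangle=F_\ell(i\pi)$.

We use the following known results; see [3, §§1, 3], which rest on [14, 15]. For small $\lambda$, local expectations are continuous in $\lambda$. There is an analytic function $K=1+O(\lambda)$ such that, as $x\to+\infty$ and uniformly in $\lambda$,
$$\langle a^+_0a^-_x\rangle=Z\,\frac{\sin p_Fx}{x^{1+\eta}}+O(x^{-5/4}),\qquad 2\eta=K+K^{-1}-2,\tag{3}$$
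$$\langle S^3_0;S^3_x\rangle=-\frac{K}{2\pi^2x^2}+\cos(2p_Fx)\,\Omega(x)+O(x^{-5/2}).\tag{4}$$
Here $Z=1/\pi+O(\lambda)$, $\Omega(x)\to0$ and $\Omega(x+1)-\Omega(x)=O(x^{-5/2})$. The truncated correlation (4) sums to zero over $x\in\mathbb Z$. Therefore $\operatorname{Var}N_{\ell+1}-\operatorname{Var}N_\ell=-\sum_{|x|\ge\ell}\langle S^3_0;S^3_x\rangle$, and
$$\operatorname{Var}N_\ell=\frac K{\pi^2}\log\ell+\text{const}+O(\ell^{-1/2}).\tag{5}$$
We also use the boundedness of the running couplings, stated as (F) in §3.

**Theorem 1.1.** *Given $v$ and $p_F$, there is $\lambda_0>0$ such that, for $|\lambda|\le\lambda_0$,*
$$\langle S^+_0S^-_\ell\rangle=\frac{\mathcal A}{\ell^{1/(2K)}}\big(1+O(\ell^{-\delta})\big),\qquad \mathcal A>0,\quad\delta=10^{-3}.\tag{6}$$
*Moreover $\rho=p_F/\pi$ and, for every $\theta\in(0,2\pi)$,*
$$F_\ell(i\theta)=e^{i(\theta-\pi)\rho\ell}\;\ell^{-\frac1{2K}-\frac K2(1-\theta/\pi)^2}\big(\mathcal A(\theta)+o(1)\big),\tag{7}$$
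*where $\mathcal A(\theta)$ is analytic and $\mathcal A(\pi)=\mathcal A$.*

Combined with [3, Theorem 1.1], this adds the transverse exponent $X_\perp$ to the universal relations:
$$X_\perp=\frac1{2K}=\frac1{2\pi\kappa v_s}=\frac12+\lambda\,\frac{\hat v(0)-\hat v(2p_F)}{2\pi\sin p_F}+O(\lambda^2).\tag{8}$$
Both signs of $\lambda$ are allowed, and so is half filling. Formula (7) is the prediction of [16] for anyons. The identity $\rho=p_F/\pi$ is Luttinger's sum rule (compare [17]). The theorem is limited to equal times and weak coupling, and $\delta$ is not optimized.

The proof has two parts. For real $s$, the string is a gauge field, which we remove by a chiral phase rotation of the fermions. This is a lattice version of a classical device for the Schwinger model [18]. We then reach $s=i\pi$ by the maximum principle, using the periodicity of $F_\ell$. In the solvable case this periodicity was used in [10] to identify oscillating terms.

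## 2 Proof of Theorem 1.1

The renormalization group is needed only for real $s$.

**Lemma 2.1.** *For small $\lambda$ there is a real $\tilde K$, tending to $1$ as $\lambda\to0$, such that for every $R>0$ and all real $|s|\le R$,*
$$F_\ell(s)=e^{s\rho\ell}\,\ell^{\frac{Ks^2}{2\pi^2}-1-\eta}\Big[\sum_{\omega=\pm}c_\omega(s)\,e^{i\omega p_F\ell}\,\ell^{\,i\omega\tilde Ks/\pi}+O(\ell^{-1/100})\Big],\tag{9}$$
$$\langle e^{sN_\ell}\rangle\le C\,e^{s\rho\ell}\,\ell^{\frac{Ks^2}{2\pi^2}+4}.\tag{10}$$
*The $c_\omega(s)$ and the constants are bounded uniformly in $\lambda$ and $|s|\le R$.*

We prove the lemma in §3 and deduce the theorem here. Define the entire function $G_\ell$ by
$$F_\ell(s)=e^{s\rho\ell-ip_F\ell}\;\ell^{\frac{Ks^2}{2\pi^2}-\frac{i\tilde Ks}\pi-1-\eta}\;G_\ell(s),\tag{11}$$
and consider the rectangle $|\operatorname{Re}s|\le R$, $0\le\operatorname{Im}s\le2\pi$. Since $a^+_0a^-_\ell$ commutes with $N_\ell$, we have $|F_\ell(s)|\le\langle e^{\operatorname{Re}s\,N_\ell}\rangle$. So $G_\ell=O(\ell^6)$ on the vertical sides.

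On the horizontal sides, (9) and $F_\ell(s+2\pi i)=F_\ell(s)$ give, for real $t$,
$$G_\ell(t)=c_-(t)+c_+(t)\,e^{2ip_F\ell}\ell^{2i\tilde Kt/\pi}+O(\ell^{-1/100}),\tag{12}$$
$$G_\ell(t+2\pi i)=m_\ell(t+2\pi i)\big[c_+(t)+c_-(t)\,e^{-2ip_F\ell}\ell^{-2i\tilde Kt/\pi}+O(\ell^{-1/100})\big],\tag{13}$$
where
$$m_\ell(s)=e^{2i(p_F-\pi\rho)\ell}\;\ell^{\,2(\tilde K-K)(1+is/\pi)}.$$
Take $\lambda$ so small that $2|\tilde K-K|\le\delta/2$. Then $|m_\ell|^{\pm1}\le\ell^{\delta/2}$ on the rectangle.

Let $\mathcal D=\{|\operatorname{Re}s|\le1,\ 0\le\operatorname{Im}s\le3\pi/2\}$. Fix $R$ so large that, seen from $\mathcal D$, the bottom side has harmonic measure at least $1/5$ and the vertical sides at most $\delta/14$. Subharmonicity of $\log|g_\ell|$ gives:

(∗) *If $g_\ell$ is entire, $O(\ell^{-1/100})$ on the bottom, $O(\ell^{\delta/2})$ on the top and $O(\ell^7)$ on the vertical sides, then $g_\ell=O(\ell^{-\delta})$ on $\mathcal D$.*

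Near $s=i\pi$ the same conclusion holds with top and bottom exchanged.

To remove the oscillating terms, let $\tau_0+\tau_1z+\tau_2z^2$ be the polynomial with roots $e^{2ip_F}$, $e^{-2\pi i\rho}$ and value $1$ at $z=1$. Its coefficients are bounded, since $\rho\to p_F/\pi$ as $\lambda\to0$. Put $\tilde G_\ell=\sum_j\tau_jG_{\ell+j}$. By (12) and (13), for a bounded function $\tilde c$,
$$\tilde G_\ell(t)=c_-(t)+O(\ell^{-1/100}),\qquad(\tilde G_\ell/m_\ell)(t+2\pi i)=\tilde c(t)+O(\ell^{-1/100}).\tag{14}$$

Let $\ell\le\ell'\le2\ell$. Apply (∗) to $\tilde G_{\ell'}-\tilde G_\ell$ and sum over dyadic lengths. This gives $\tilde G_\ell=G+O(\ell^{-\delta})$ on $\mathcal D$, with $G$ continuous on $\mathcal D$ and analytic inside. By (3), $G(0)=iZ/2\ne0$, so the interior zeros of $G$ are isolated.

Next apply the exchanged form of (∗) to $\tilde G_{\ell'}/m_{\ell'}-\tilde G_\ell/m_\ell$. It gives $(m_\ell/m_{\ell'}-1)G\to0$ near $i\pi$. The choice $\ell'=\ell+1$ forces $\rho=p_F/\pi$, and then $\ell'=2\ell$ forces $\tilde K=K$. Thus $m_\ell=1$.

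It remains to pass from $\tilde G_\ell$ to $G_\ell$. Put $\partial G_\ell=G_{\ell+1}-G_\ell$. By (12) and (13), the function
$$\partial G_{\ell'}(s)-e^{2ip_F(\ell'-\ell)}(\ell'/\ell)^{2iKs/\pi}\,\partial G_\ell(s)$$
satisfies the hypotheses of (∗). Hence, for $0<\theta\le3\pi/2$,
$$|\partial G_{\ell'}(i\theta)|\le(\ell'/\ell)^{-2K\theta/\pi}|\partial G_\ell(i\theta)|+C\ell^{-\delta}.\tag{15}$$
Iterating with $\ell=\lceil\ell'/2\rceil$, we find $\partial G_\ell(i\theta)\to0$ and $\partial G_\ell(i\pi)=O(\ell^{-\delta})$. Since $G_\ell-\tilde G_\ell$ is a combination of $\partial G_\ell$ and $\partial G_{\ell+1}$, we get $G_\ell(i\theta)\to G(i\theta)=:\mathcal A(\theta)$.

Inserting $1+\eta=(K+K^{-1})/2$ in (11) gives (7), with error $O(\ell^{-\delta})$ at $\theta=\pi$. The remaining angles follow from $F_\ell(2\pi i-i\theta)=\overline{F_\ell(i\theta)}$, which holds because $H$ is real.

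Finally, the error at $\theta=\pi$ is uniform in $\lambda$, so the real number $\mathcal A=\mathcal A(\pi)$ is continuous in $\lambda$. At $\lambda=0$ it is the amplitude of the XX chain, a positive constant times $(\sin p_F)^{1/2}$ [8, 9]. So $\mathcal A>0$ for small $\lambda$. ∎

## 3 Proof of Lemma 2.1

We use the Grassmann representation of [3, §2], with points $\mathbf x=(x,x_0)\in\mathbb Z\times\mathbb R$. The free covariance is the inverse of $\partial_0+(v_s/\sin p_F)(\cos p_F-\cos k)$. The interaction $\mathcal V$, counterterms included, is $O(\lambda)$. Identities between integrals are meant at finite volume and temperature. We write the bounds in the limit, which is justified after Lemma 3.3.

**The flow without sources.** Write $\psi^\pm=\psi^\pm_{\rm uv}+\sum_\omega e^{\mp i\omega p_Fx}\psi^\pm_\omega$. The kinetic operator of $\psi_\omega$ is $D_\omega=\partial_0-i\omega v_s\partial_x+O(\partial_x^2)$; we often omit $\omega$.

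Let $\chi$ be a smooth function of $|\mathbf k|=(k_0^2+v_s^2k^2)^{1/2}$, equal to $1$ below $a/2$ and to $0$ above $a$, with $a$ small and fixed. Let $\gamma$ be a large integer and $\chi_n=\chi(\gamma^n\,\cdot)$. The operation $\mathcal S_n$ multiplies every leg of a kernel by $\chi(\gamma^n\mathbf k/2)$. It does not change a functional of a field with covariance $\chi_n/D$.

For an even functional $U$, define the vacuum term $e_n(U)$ and the new potential $\mathcal R_nU=\mathcal S_{n+1}\tilde U$ by $\tilde U(0)=0$ and
$$e^{e_n(U)-\tilde U(\psi)}=\int P_{\Gamma_n}(d\varphi)\exp\Big[-(U-z_nQ_n)\Big(\frac{\psi+\varphi}{\sqrt{1+z_n}}\Big)\Big],\tag{16}$$
$$Q_n=\mathcal S_n\sum_\omega\int\psi^+_\omega D_\omega\psi^-_\omega,\qquad\Gamma_n=\frac1D\Big[\frac{(1+z_n)\chi_n}{1+z_n\chi_n}-\chi_{n+1}\Big].$$
Up to a factor independent of $U$, we have $\int P_{\chi_n/D}\,e^{-U}=e^{e_n(U)}\int P_{\chi_{n+1}/D}\,e^{-\mathcal R_nU}$.

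Let $V_0$ be $\mathcal S_0$ applied to the effective potential of the field with covariance $\chi_0/D$, and let $V_{n+1}=\mathcal R_nV_n$. This is the flow of [3, §3], for which the following is proved in [14, 15].

**(F)** *Given $\gamma$, for small $\lambda$ the counterterms and the real numbers $z_n$ can be chosen so that $z_n$, $\gamma^n\hat V_{n,2}(0)$, $\nabla\hat V_{n,2}(0)$ and $\hat V_{n,4}(0)$ are $O(\lambda)$, uniformly in $n$.*

Here $V_{n,m}$ is the kernel with $m$ legs. The result is uniform in volume and temperature, with the smallest allowed momenta in place of zero. We keep these $z_n$ when sources are added.

**Norms.** Fix a set $\mathcal C$ of one or two points. On scale $n$, for a finite set $X$, put
$$r(X)=1+\gamma^{-n}\operatorname{diam}X,\qquad d(X)=r(X)+\gamma^{-n}\operatorname{dist}(X,\mathcal C).$$
For a functional with antisymmetric kernels $W_m$, regarded as measures, and for $0\le\alpha\le q\le20$, put
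$$\|W\|_{q,\alpha}=\sum_{m\ge1}(\xi\gamma^{-n/2})^m\sup_\square\int_{\mathbf x_1\in\square}r^q\,(d/r)^\alpha\,|W_m|.\tag{17}$$
The supremum is over squares of side $\gamma^n$, and field labels are summed.

The *cluster* $X$ of a connected term is the set of all its internal and external points, and $|X|$ counts them with multiplicity. We regard a vacuum term as a measure, by sharing it equally among the points of its cluster. Its norm is $\|e\|_\alpha=\sup_\square\int_\square d^\alpha|e|$.

Constants $C_*$ are independent of $\gamma$ and $\xi$, while constants $C$ may depend on them. No constant depends on $n$, $\ell$ or $\lambda$. Only finitely many values of $\alpha$ occur, none equal to $2$.

**Lemma 3.1.** *For large $\gamma$ one can choose $\xi$, and then $\varepsilon_0$, so that the following holds when $|z_n|,\|U\|_{q,0}\le\varepsilon_0$.*

*(a) $\mathcal R_n$ and $e_n$ are analytic. Their $k$-th derivatives, applied to $W_1,\dots,W_k$, are integrals over clusters, of norm at most $C_k\prod_i\|W_i\|_{q,\alpha_i}$. This bound holds with the absolute value of the integrand and with the weight $|X|^3r(X)^q\prod_i(d(X)/r(X))^{\alpha_i}$. Each $W_i$ may refer to its own set $\mathcal C$.*

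*(b) $\mathcal R_n'(U)-\mathcal S_{n+1}$ has norm at most $\gamma^{-3}$.*

*(c) On kernels with $m$ legs, $\mathcal S_{n+1}$ has norm at most $C_*^m\gamma^{(2-\alpha)_+-m/2}$. For $q\ge4$ there is an extra factor $\gamma^{-1}$ in each of these cases:*

- *$\alpha=0$ and two legs have the same labels;*
- *$\alpha=0$ and the kernel is translation invariant and vanishes at zero momentum (the factor is $\gamma^{-2}$ if its gradient vanishes too);*
- *$m=1$, $\alpha=8$, $\mathcal C$ is one point and the kernel has zero integral.*

The proof is in Appendix A. By (a), the exponents $\alpha_i$ add. Also, a factor bounded by $|X|^3r^j(r/d)^{\alpha'}$ in the integrand lowers $q$ by $j$ and raises $\alpha$ by $\alpha'$. By (b) and (c),
$$\|\mathcal R'_n(U)\|\le\begin{cases}\gamma^{(2-\alpha)_+-0.99}&\text{on even functionals,}\\ \gamma^{-0.49}&\text{on odd functionals, if }\alpha>2.\end{cases}\tag{18}$$
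In particular, every even perturbation with $\alpha\ge3/2$ contracts, with no subtraction.

Write $V_n=V^{\rm c}_n+V^{\rm u}_n$, where $V^{\rm c}_n$ has equally many $\psi^+_\omega$ and $\psi^-_\omega$ for each $\omega$, and $V^{\rm u}_n$ is the umklapp part. Then
$$\|V_n\|_{20,0}\le C|\lambda|,\qquad\|V^{\rm u}_n\|_{20,0}\le C|\lambda|\gamma^{-0.9n}.\tag{19}$$
Indeed, $V^{\rm u}_n$ has no quadratic term, by momentum conservation, and its quartic terms have two equal labels. So it contracts by $C_*/\gamma$. The same is true of $V^{\rm c}_n$ after subtracting the smeared local terms controlled by (F). Both bounds follow by induction, since $\mathcal R_n0=O(z_n)$ and $\mathcal R_nV^{\rm c}_n$ has no umklapp part.

The next lemma, proved in Appendix C, extracts the two leading directions of a linear flow.

**Lemma 3.2.** *Let $\mathcal B_n$ be Banach spaces, with linear maps $\mathsf p_n:\mathcal B_n\to\mathbb C^2$ and $\mathsf i_n:\mathbb C^2\to\mathcal B_n$ of norm at most $C_*$ such that $\mathsf p_n\mathsf i_n=1$. Let $T_n:\mathcal B_n\to\mathcal B_{n+1}$ satisfy $\|T_n-\mathsf i_{n+1}\mathsf p_n\|\le C_*/\gamma$. Let $\Psi_0:\mathbb C^2\to\mathcal B_0$ be injective with $\|\Psi_0c\|\le C_*|\mathsf p_0\Psi_0c|$, and put $\Psi_{n+1}=T_n\Psi_n$, $\mathsf Z_n=\mathsf p_n\Psi_n$.*

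*For large $\gamma$, $\|\mathsf Z_n^{-1}\|\le C2^n$. If $x_{n+1}=T_nx_n+O(\gamma^{-\vartheta n})$ with $0.3\le\vartheta\le0.9$, there is a unique $c\in\mathbb C^2$ with $x_n=\Psi_nc+O(\gamma^{-\vartheta n})$. It satisfies $c=\mathsf Z_n^{-1}\mathsf p_nx_n+O(2^n\gamma^{-\vartheta n})$.*

**The flow in a gauge field.** For a real field $A=(A_0,A_1)$ and $\mathbf e=(1,0)$, put
$$B(A)=-\int d\mathbf x\,\Big[A_0\psi^+_{\mathbf x}\psi^-_{\mathbf x}+\tfrac12(e^{A_1}-1)\psi^+_{\mathbf x+\mathbf e}\psi^-_{\mathbf x}+\tfrac12(e^{-A_1}-1)\psi^+_{\mathbf x}\psi^-_{\mathbf x+\mathbf e}\Big].\tag{20}$$
For a real function $b$, let $\mathcal T_b$ be the substitution $\psi^\pm_{\mathbf x,\omega}\to e^{\mp i\omega b(\mathbf x)}\psi^\pm_{\mathbf x,\omega}$. It preserves all the norms, however large $b$ is. We write $\partial=(\partial_0,\partial_1)$, with $\partial_1$ the forward difference.

In Appendix B we show that, if $A$ and $\partial b$ are uniformly small,
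$$\int P(d\psi)\,e^{-\mathcal V-B(A)}=e^{e_{-1}}\int P_{\chi_0/D}(d\psi)\,e^{-U_0},\tag{21}$$
with the following properties.

- For $A=b=0$, $U_0=V_0$.
- Both $e_{-1}$ and $\mathcal T_b^{-1}U_0$ have cluster expansions as in Lemma 3.1(a), in which $b$ enters only through differences within a cluster. The same holds for $\mathcal T_b^{-1}O_0$, where $O_0$ is the image of an inserted observable $O$.
- For $\lambda=0$, constant $A$ and affine $b$, the first order term of $U_0$ is quadratic. Its zero momentum value is
$$(v_s\partial_1b-A_0)+i\omega(\partial_0b+v_sA_1).\tag{22}$$

Let $U_{n+1}=\mathcal R_nU_n$ and write $U_n=V^{\rm c}_n+\mathcal T_bY_n$. Then
$$Y_{n+1}=\Phi^b_n(Y_n),\qquad\Phi^b_n(Y)=\mathcal T_b^{-1}\big[\mathcal R_n(V^{\rm c}_n+\mathcal T_bY)-V^{\rm c}_{n+1}\big].\tag{23}$$
The derivative of $\Phi^b_n$ obeys (18), and $Y_n=V^{\rm u}_n$ when $A=b=0$. For $n\ge-1$, let $\mu_n$ be the vacuum measure of step $n$ minus its value at $A=b=0$.

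**Lemma 3.3.** *There are real numbers $\tilde K$ and $\tilde v$, tending to $1$ and $\sin p_F$ as $\lambda\to0$, with the following property. Put*
$$M\partial b=\tilde K^{-1}(\tilde v\,\partial_1b,\,-\tilde v^{-1}\partial_0b).\tag{24}$$
*Suppose that, with $d=1+\operatorname{dist}(\mathbf x,\mathcal C)$ and $\varepsilon$ small enough,*
$$|\partial b|\le\varepsilon d^{-0.99},\qquad|\partial^2b|+|A-M\partial b|\le\varepsilon d^{-3/2}.\tag{25}$$
*Then, for the data $(tA,tb)$ with $|t|\le1$, we have $\mu_n=t\mu^1_n+t^2\mu^2_n+\mu^{\rm r}_n(t)$ and*
$$\|Y_n\|_{14,0}\le C(\varepsilon+|\lambda|)\gamma^{-n/3},\qquad\|\mu^{\rm r}_n\|_{12/5}\le C|t|^3\gamma^{-n/3}.\tag{26}$$

*Proof.* Both $V^{\rm c}_n$ and the propagators conserve each chirality. So $b$ enters $\Phi^b_n$ and $\mu_n$ through a factor $e^{i\phi}$ in each cluster, where $\phi$ is a sum of at most $|X|$ differences of values of $b$ on $X$. Integrating (25) along paths gives
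$$|\phi|\le C\varepsilon\gamma^{0.01n}\,|X|\,r\,(r/d)^{0.99}.\tag{27}$$
Every term of $\Phi^b_n(Y)$ contains $Y$, except the one from $\mathcal R_nV^{\rm c}_n-V^{\rm c}_{n+1}$. That term is $O(\gamma^{-0.9n})$ by (19).

*Choice of $M$.* Take $A$ constant and $b$ affine. The first order term $J_n$ of $Y_n$ is translation invariant, and
$$J_{n+1}=\mathcal R'_n(V_n)J_n+\partial_t\Phi^{tb}_n(V^{\rm u}_n)\big|_{t=0}.\tag{28}$$
Here $|\phi|\le C\gamma^n|X|r$, so the last term is $O(\gamma^{0.1n})$ in the norm $(19,0)$.

Apply Lemma 3.2 to $x_n=\gamma^{-n}J_n$, with $\vartheta=0.9$, $T_n=\gamma^{-1}\mathcal R'_n(V_n)$, $\Psi_0=\mathsf i_0$ and
$$(\mathsf p_nW)_\omega=\xi^2\gamma^n\hat W_{2,\omega}(0),\qquad\mathsf i_nc=\xi^{-2}\gamma^{-n}\mathcal S_n\sum_\omega c_\omega\int\psi^+_\omega\psi^-_\omega.$$
Its hypotheses follow from Lemma 3.1(b, c). We obtain a vector $c$, linear in $(A,\partial b)$, which vanishes exactly when $\|J_n\|_{19,0}=O(\gamma^{0.1n})$.

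At $\lambda=0$, $\xi^{-2}c$ is (22). The last formula of Lemma 3.2 shows that $c$ is continuous at $\lambda=0$. So, for small $\lambda$, the equation $c=0$ has a unique solution $A=M\partial b$, close to the free one.

Complex conjugation combined with $\omega\to-\omega$ is a symmetry of the flow, so $M$ is real. The reflection $x\to-x$, $\omega\to-\omega$ is also a symmetry. It reverses $A_1$ and $\partial_0b$ and preserves $A_0$ and $\partial_1b$. Hence $M$ has the form (24).

*First order.* For data obeying (25), the first Taylor coefficient $Y^1_n$ also satisfies (28). Let $\beta_n$ equal $\partial b$ where $\operatorname{dist}(\mathbf x,\mathcal C)\ge\gamma^n$, and $0$ elsewhere. Define $I_n$ by giving it, at each set of points, the kernel of $J_n$ for the data $(A,\partial b)=(M\beta,\beta)$, where $\beta$ is the mean of $\beta_n$ over those points. Then $\|I_n\|_{19,0.99}\le C\varepsilon\gamma^{-0.89n}$.

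For $\mathbf x,\mathbf y,\mathbf z$ in a cluster,
$$|\beta_n(\mathbf x)-\beta_{n+1}(\mathbf z)|\le C\varepsilon\gamma^{-n/2}(r/d)^{3/2},$$
$$|b(\mathbf x)-b(\mathbf y)-\beta_{n+1}(\mathbf z)\cdot(\mathbf x-\mathbf y)|\le C\varepsilon\gamma^{n/2}\,r\,(r/d)^{3/2}.$$
These follow from the bound on $\partial^2b$ if $d\ge4\gamma r$, and from the bound on $\partial b$ otherwise. Therefore $I_n$ satisfies the recursion of $Y^1_n$ up to $O(\varepsilon\gamma^{-0.4n})$ in the norm $(19,3/2)$. Likewise (25) gives $\|Y^1_0-I_0\|_{19,3/2}\le C\varepsilon$. This norm contracts by $\gamma^{-0.49}$, so $\|Y^1_n-I_n\|_{19,3/2}\le C\varepsilon\gamma^{-0.4n}$, and
$$\|Y^1_n\|_{19,0.99}\le C\varepsilon\gamma^{-0.4n}.\tag{29}$$

*Higher orders.* The second coefficient satisfies
$$Y^2_{n+1}=\mathcal R'_n(V_n)Y^2_n+\tfrac12\partial_t^2\Phi^{tb}_n(V^{\rm u}_n+tY^1_n)\big|_{t=0}.$$
By (27) and (29), the last term is $O(\varepsilon^2\gamma^{-0.39n})$ in the contracting norm $(17,3/2)$. The same bound follows for $Y^2_n$.

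Put $\mathcal P_n(t)=V^{\rm u}_n+tY^1_n+t^2Y^2_n$ and $Y^{\rm r}_n=Y_n-\mathcal P_n$. Then
$$Y^{\rm r}_{n+1}=\big[\Phi^{tb}_n(\mathcal P_n+Y^{\rm r}_n)-\Phi^{tb}_n(\mathcal P_n)\big]+\big[\Phi^{tb}_n(\mathcal P_n)-\mathcal P_{n+1}\big].$$
The second bracket is the third order Taylor remainder of $t\mapsto\Phi^{tb}_n(\mathcal P_n(t))$. In its third derivative, each factor $\phi$ or $\dot{\mathcal P}_n$ contributes $0.99$ to $\alpha$, and $\ddot{\mathcal P}_n$ contributes $3/2$. The total always exceeds $12/5$. The factors $\phi$ cost at most $\gamma^{0.03n}$ and three units of $q$. So this bracket is $O(\varepsilon^3|t|^3\gamma^{-0.36n})$ in the norm $(14,12/5)$.

The first bracket contracts in that norm. The bounds at $n=0$ follow in the same way from the expansion for (21). By induction, $U_n$ stays in the domain of Lemma 3.1 and $\|Y^{\rm r}_n\|_{14,12/5}\le C\varepsilon^3|t|^3\gamma^{-0.36n}$. The same decomposition, with $e_n$ in place of $\mathcal R_n$, bounds $\mu^{\rm r}_n$. ∎

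If $A$ and $b$ have compact support, $\|U_0-V_0\|_{14,3}$ is finite, and by (18) $\|U_n-V_n\|_{14,3}$ decays geometrically. So
$$E(A):=\log\langle e^{-B(A)}\rangle=\sum_{n\ge-1}\mu_n(\mathbb Z\times\mathbb R)$$
converges absolutely. This also justifies the limit of infinite volume and zero temperature. Any fixed number of steps converges in that limit. After enough steps $U_n-V_n$ is small in the norm $(14,3)$, and (18) alone controls all later steps, uniformly in volume and temperature.

**The string as a gauge field.** Let $|s|\le R$ be real. Put $\zeta=x+i\tilde vx_0$ and
$$\Lambda(\zeta)=\log\frac{\zeta-1/2}{\zeta-\ell+1/2},$$
with cut $[1/2,\ell-1/2]$ and $\Lambda(\infty)=0$. Let $L(\zeta)$ be a radial smoothing of $\log|\zeta|$ on scale $\ell_0$, equal to it for $|\zeta|\ge\ell_0$. Let $\sigma$ be a smooth cutoff on scale $\ell^4$, equal to $1$ for $|\zeta|\le\ell^4$. For $\ell\ge10\ell_0$ define
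$$f=\frac s{2\pi}\,\sigma\operatorname{Im}\Lambda,\qquad b=\frac{\tilde Ks}{2\pi}\,\sigma\,\big[L(\zeta-\tfrac12)-L(\zeta-\ell+\tfrac12)\big],\tag{30}$$
and let $A^\sharp=\partial f$ for $x_0\ne0$. This field is bounded.

Adding $B(A^\sharp)$ to the action replaces $H$ by $e^QHe^{-Q}-\partial_0Q$, where $Q(x_0)=\sum_xf(x,x_0)a^+_xa^-_x$. The evolution from $y_0$ to $x_0$, on either side of time zero, is then $e^{Q(x_0)}e^{-(x_0-y_0)H}e^{-Q(y_0)}$. Now $f(x,0^\pm)=\mp s/2$ for $0<x<\ell$, and $f(x,0)=0$ otherwise. So the net effect is to insert $e^{sN_\ell}$.

Let $A=M\partial b$ in the two discs of radius $\ell_0$ around the branch points, and $A=A^\sharp$ elsewhere. Take $\mathcal C=\{(0,0),(\ell,0)\}$. By the Cauchy–Riemann equations, $A-M\partial b$ comes only from discretization and from $\partial\sigma$. Hence
$$|\partial b|\le CR(\ell_0+d)^{-1},\qquad|\partial^2b|+|A-M\partial b|\le CR(\ell_0+d)^{-7/4}.$$
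Thus (25) holds if $\ell_0=\ell_0(R)$ is large. From now on constants may depend on $R$.

Write $B(A^\sharp)=B(A)+B^++B^-$, with $B^+$ supported at the left disc and $B^-$ at the right one. Put $O^+=\psi^+_{(0,0)}e^{-B^+}$ and $O^-=e^{-B^-}\psi^-_{(\ell,0)}$. These need not be small, but each has bounded norm $(8,8)$ relative to its own end point. With $\langle\cdot\rangle_A$ the normalized expectation in the field $A$,
$$F_\ell(s)=e^{E(A)}\langle O^+O^-\rangle_A,\qquad\langle e^{sN_\ell}\rangle=e^{E(A)}\langle e^{-B^+-B^-}\rangle_A.\tag{31}$$

**The vacuum factor.** Let $\ell\le\ell'\le2\ell$, and write $\Delta$ for the change of a quantity between the two lengths. Let $d'$ and $\|\cdot\|'$ refer to $\mathcal C'=\{(\ell,0),(\ell',0)\}$. The singularities at the left end cancel, so $|\Delta A|+|\partial\Delta b|\le C/d'$.

In (23), a change of $Y_n$ is amplified by at most $\gamma^{0.02}$ when $\alpha=0.99$. The change of $b$ is controlled by (27), applied to $\Delta b$. Hence
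$$\|\Delta Y_n\|'_{13,0.99}+\|\Delta\mu_n\|'_{0.99}\le C\gamma^{0.03n}.\tag{32}$$
The same comparison applies to the right ends, after translating them to the same point.

Split $E(A)=E^{\rm near}+E^{\rm far}$. The first part collects the steps with $\gamma^n\le\ell^{1/10}$ and the points within $\ell^{1/5}$ of the ends. We use the same thresholds for both lengths. By (32), $\Delta E^{\rm near}=O(\ell^{-1/2})$. By (26), $E^{\rm far}$ is a polynomial $\alpha_1s+\alpha_2s^2$ plus $O(\ell^{-1/30})$. So, for some polynomial $\mathsf P$ of this form,
$$\Delta E(A)=\mathsf P(s)+O(\ell^{-1/30}),\qquad|s|\le R.$$

To identify $\mathsf P$, choose $s_0>0$, independent of $\ell$, so that $(A^\sharp,b)$ itself satisfies (25) for $|s|\le s_0$. Since $A^\sharp-A$ is supported in the discs, (18) shows that the two vacuum measures differ by $O(\gamma^{-n/3})$ in the norm $12/5$. So the two far parts differ by $O(\ell^{-1/30})$. Also (32) holds for $A^\sharp$. Therefore
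$$\Delta\log\langle e^{sN_\ell}\rangle=\mathsf P(s)+O(\ell^{-1/30}),\qquad|s|\le s_0.$$
On the other hand, (26) for $A^\sharp$ gives
$$\log\langle e^{sN_\ell}\rangle=s\rho(\ell-1)+\tfrac12s^2\operatorname{Var}N_\ell+O(|s|^3),$$
uniformly in $\ell$. Comparing at $s=\pm\ell^{-1/90}$ determines both coefficients of $\mathsf P$ up to $O(\ell^{-1/90})$. Using (5) and summing over dyadic lengths, we obtain, for all $|s|\le R$,
$$E(A)=s\rho\ell+\frac{Ks^2}{2\pi^2}\log\ell+E_\infty(s)+O(\ell^{-1/90}),\tag{33}$$
with $E_\infty$ bounded.

**The end points.** One integration step sends an even insertion $W$ to $\mathcal R'_n(U_n)W$ plus the constant $-e'_n(U_n)W$. By (18), the expectation of $W$ is a geometrically convergent series, bounded by $C\|W\|_{4,4}$. For $W=e^{-B^+-B^-}-1$ this norm is $O(\ell^4)$. Together with (31) and (33), this proves (10).

The odd insertions evolve by $O^\pm_{n+1}=\mathcal R'_n(U_n)O^\pm_n$, so $\|O^\pm_n\|_{8,8}\le C\gamma^{-0.49n}$. We have $\langle O^+O^-\rangle_A=\sum_{n\ge-1}\mathcal K_n$, where $\mathcal K_n$ is the expectation of the terms in which the two insertions first become connected at step $n$.

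Such a cluster links both ends. The weights of its vertices and lines dominate $(1+\gamma^{-n}\operatorname{diam}(X\cup\mathcal C))^8$. Four of these powers suffice to bound the expectation, so
$$|\mathcal K_n|\le C(1+\gamma^{-n}\ell)^{-4}\,\|O^+_n\|_{8,8}\,\|O^-_n\|_{8,8}.\tag{34}$$
By (19) and (26), $\|U_k-V_k\|_{14,0}\le C\gamma^{-k/3}$. So replacing $U_k$ by $V_k$ for all $k\ge n$ changes $\mathcal K_n$ by at most $C\gamma^{-n/3}$ times the right side of (34).

We compare $O^\pm$ with the operators
$$a^\pm_{x,\omega}=\frac{a^\pm_{x+1}-e^{\pm i\omega p_F}a^\pm_x}{\mp2i\omega\sin p_F},$$
which select one Fermi point. For the left end, apply Lemma 3.2 to odd functionals with one more $\psi^+$ than $\psi^-$. Take $x_n=\gamma^{n/2}O^+_n$, $T_n=\gamma^{1/2}\mathcal R'_n(V_n)$, $\vartheta=0.3$ and
$$(\mathsf p_nW)_\omega=\xi\gamma^{-n/2}\int W_{1,\omega},\qquad\mathsf i_nc=\xi^{-1}\gamma^{n/2}\mathcal S_n\sum_\omega c_\omega\psi^+_{\mathbf 0,\omega}.$$
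Let $\Psi_0$ be given by the images of $a^+_{0,\omega}$ at $A=b=0$. By translation invariance, $\mathsf Z_n$ is diagonal.

We obtain bounded coefficients $c^+_\omega$ such that $O^+_n$ equals the source-free flow of $\sum_\omega c^+_\omega a^+_{0,\omega}$ up to $O(\gamma^{-0.8n})$. The right end gives $c^-_\omega$ in the same way. By (34), the total error from these replacements is at most
$$C\sum_n(1+\gamma^{-n}\ell)^{-4}\gamma^{-1.29n}=O(\ell^{-5/4}).$$
Computing $\langle a^+_{0,\omega}a^-_{\ell,\omega'}\rangle$ from (3), we get
$$\langle O^+O^-\rangle_A=\sum_\omega\frac{\omega Z}{2i}\,c^+_\omega c^-_\omega\,e^{i\omega p_F\ell}\,\ell^{-1-\eta}+O(\ell^{-5/4}).\tag{35}$$

It remains to find how $c^\pm_\omega$ depend on $\ell$. The functional $\hat O_n=\mathcal T_b^{-1}O^+_n$ obeys $\hat O_{n+1}=(\Phi^b_n)'(Y_n)\hat O_n$, and it involves only differences of $b$. If $d$ refers to the origin, every cluster satisfies $\gamma^{-n}\ell\le2(d'/r)\,d$. So, at the cost of two powers of $d$, the decay in $d'/r$ supplied by (27) and (32) becomes a factor $(\gamma^n/\ell)^{0.99}$. Since $\Delta O^+=O(1/\ell)$, induction gives
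$$\|\Delta\hat O_n\|_{6,6}\le C\gamma^{2n}\ell^{-0.99}.$$

The number $e^{i\omega b(\mathbf 0)}\int O^+_{n,1,\omega}$ is the integral of the one-leg kernel of $\hat O_n$ against $e^{-i\omega(b(\mathbf x)-b(\mathbf 0))}$. This phase changes by at most $C(1+|\mathbf x|)\ell^{-0.99}$ between the two lengths. Since $\mathsf Z_n$ is diagonal, the last formula of Lemma 3.2 gives
$$\big|\Delta\big(e^{i\omega b(\mathbf 0)}c^+_\omega\big)\big|\le C\big(\gamma^{3n}\ell^{-0.99}+\gamma^{-n/4}\big).$$
Choose $\gamma^n\asymp\ell^{1/5}$. Then $e^{i\omega b(0,0)}c^+_\omega$ converges as $\ell\to\infty$, with error $O(\ell^{-1/20})$. The same holds for $e^{-i\omega b(\ell,0)}c^-_\omega$. Finally, by (30),
$$b(\ell,0)-b(0,0)=\frac{\tilde Ks}\pi\big[\log\ell-L(\tfrac12)\big]+O(1/\ell).$$
Inserting this in (35), and using (31) and (33), gives (9). ∎

## Appendix A. Proof of Lemma 3.1

The estimates are of a standard kind; see [19] for a similar Banach space formulation. We check that they accommodate the weights (17).

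*(c)* Each smearing kernel has range $\gamma^{n+1}$ and weighted $L^1$ norm at most $C_*$. The change of the prefactor in (17) gives $\gamma^{-m/2}$. Showing the scale as a subscript, we have $r_{n+1}\le r_n$ and $d_{n+1}/d_n\le\gamma^{-1}+d_n^{-1}$. The sum of $(\gamma^{-1}+d_n^{-1})^\alpha$ over the $\gamma^2$ small squares of a large one is at most $C_*\gamma^{(2-\alpha)_+}$. This is the general bound.

In the three special cases we may subtract a term from the product of the smearing kernels without changing the result. That term is, respectively, its value with two points exchanged, its Taylor polynomial at coinciding points, or its value at the point of $\mathcal C$.

In the first two cases this produces a factor $\min(1,r_n/\gamma)^j$, with $j=1$ or $2$, and
$$\min(1,r_n/\gamma)^j\,r_{n+1}^q\le C_*\gamma^{-j}r_n^q .$$
In the third case it produces $\min(1,d_n/\gamma)$, and the sum over small squares is at most $C_*/\gamma$.

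*(a)* The propagator satisfies $|\Gamma_n(\mathbf x)|\le C\gamma^{-n}(1+\gamma^{-n}|\mathbf x|)^{-30}$ and has Gram constant $C\gamma^{-n/2}$. The Battle–Brydges–Federbush formula writes a truncated expectation of $k$ monomials as a sum over trees. Each tree contributes $k-1$ propagators and an average of Gram determinants. If $m'$ fields are contracted, there are at most $k!\,C^{m'}$ trees.

For a cluster $X$ made of sets $X_i$ joined by lines $l$,
$$r(X)\le\prod_ir(X_i)\prod_l(1+\gamma^{-n}|l|),\qquad\frac{d(X)}{r(X)}\le\frac{d(X_i)}{r(X_i)}.$$
So the weight of the cluster is absorbed by the vertices and lines. The weight of the external points is at most a constant times that of the cluster.

Now integrate along the tree, starting from its leaves. Each contracted field costs $C\gamma^{-n/2}$. Measure the result with $\xi/4$ in place of $\xi$. A vertex with $m$ legs then carries $(\xi/4+C)^m\le2^{-m}\xi^m$ for large $\xi$, and the factors $2^{-m}$ absorb $|X|^3$. The term of order $k$ is therefore bounded by $C^k$ times the product of the norms. By (c), smearing restores $\xi$ when $\gamma^{1/2}\ge4C_*$. The series converges for small $\varepsilon_0$.

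*(b)* Every term of $\mathcal R'_n(U)W-\mathcal S_{n+1}W$ contains a self-contraction of $W$, a factor $z_n$ or a vertex $U$. Its total norm is at most $C(\gamma)/\xi+C(\gamma,\xi)\varepsilon_0$ times that of $W$. ∎

## Appendix B. Derivation of the identity (21)

Put $\chi_{\rm in}=\chi(\cdot/4)$ and $\chi_{\rm out}=\chi(\cdot/8)$, and let $g_{\rm in}=\chi_{\rm in}/D$, $g_{\rm out}=\chi_{\rm out}/D$.

First integrate out everything except the fields $\psi_\omega$ with covariance $g_{\rm in}$. The covariance integrated here decays faster than any power and obeys a determinant bound [20]. So the argument of Appendix A applies, for any fixed $\xi$, once $\lambda$ and $A$ are small. This step does not involve $b$.

Now fix $\omega$ and replace $D$ by $D\chi(\cdot/16)$, which changes neither covariance. Let $u=e^{i\omega b}$, and write $X^u=u^{-1}Xu$ for an operator $X$. Call a convolution operator *short range* if it is a constant plus a rapidly decaying kernel. For such $X$, the kernel of $X^u-X$ is
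$$X(\mathbf x-\mathbf y)\big(e^{i\omega(b(\mathbf y)-b(\mathbf x))}-1\big).$$
It is $O(\sup|\partial b|)$ in every polynomially weighted norm. Hence
$$\mathsf L=(1+\chi_{\rm out}-\chi_{\rm out}^u)^{-1},\qquad w=(D^u-D)\mathsf L$$
are given by convergent Neumann series. Put
$$\mathcal M=1-\chi^u_{\rm out}+g_{\rm out}D^u=(1+g_{\rm out}w)\,\mathsf L^{-1}.$$
Since $\chi_{\rm out}\chi_{\rm in}=\chi_{\rm in}$, we have $\mathcal Mg_{\rm in}^u=g_{\rm out}\chi_{\rm in}^u$. We show below that $\mathcal M$ is invertible, so
$$g_{\rm in}=u\mathsf L\,(1+g_{\rm out}w)^{-1}g_{\rm out}\,u^{-1}\chi_{\rm in}.$$
Equivalently, for every functional $\mathcal F$,
$$\int P_{g_{\rm in}}(d\psi)\,\mathcal F(\psi^+,\psi^-)=\frac{\int P_{g_{\rm out}}(d\psi)\,e^{-\psi^+w\psi^-}\,\mathcal F(\psi^+u^{-1}\chi_{\rm in},\,u\mathsf L\psi^-)}{\det\mathcal M\,\det\mathsf L}.\tag{36}$$

The logarithm of $\det\mathsf L$ is a convergent sum of closed chains of rapidly decaying kernels. We need the same for $\det\mathcal M$, although $\mathcal M$ contains the long range operator $g_{\rm out}$.

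Introduce the row $\mathsf r=(g_{\rm out},1)$ and the column $\mathsf v=(D,1-\chi_{\rm out})^T$. Then $\mathsf r\mathsf v=1$ and $\mathcal M=\mathsf r\mathsf v^u$. The projection
$$\mathsf E=\mathsf v\mathsf r=\begin{pmatrix}\chi_{\rm out}&D\\(1-\chi_{\rm out})g_{\rm out}&1-\chi_{\rm out}\end{pmatrix}$$
is short range. Since $\mathsf E^u\mathsf v^u=\mathsf v^u$, we have $\mathsf v\mathcal M=(1+\mathsf E-\mathsf E^u)\mathsf v^u$. Thus $\mathsf r^u(1+\mathsf E-\mathsf E^u)^{-1}\mathsf v$ is a left inverse of $\mathcal M$. In finite volume $\mathcal M-1$ has finite rank, so $\mathcal M$ is invertible. Moreover
$$\Pi:=\mathsf v^u\mathcal M^{-1}\mathsf r=(1+\mathsf E-\mathsf E^u)^{-1}\mathsf E$$
is a projection, given by a Neumann series of rapidly decaying kernels.

Replace $b$ by $tb$, so that $\partial_t\mathsf v^u=i\omega(\mathsf v^ub-b\mathsf v^u)$. Then
$$\partial_t\log\det\mathcal M=-i\omega\operatorname{Tr}\,b\big(\Pi-\operatorname{diag}(0,1)\big),\qquad\partial_t\Pi=-i\omega(1-\Pi)\,b\,\Pi.$$
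The first expression vanishes at $t=0$. Its derivative is $-\operatorname{Tr}\,b(1-\Pi)b\Pi=\frac12\operatorname{Tr}[b,\Pi]^2$. Therefore
$$\log\det\mathcal M=\frac12\int_0^1(1-t)\operatorname{Tr}[b,\Pi_t]^2\,dt.\tag{37}$$
This is a sum of closed chains of the required kind, and it depends only on differences of $b$.

Apply (36) for both values of $\omega$. The integrand is $\mathcal T_b$ applied to
$$e^{-\psi^+uwu^{-1}\psi^-}\,\mathcal F(\psi^+\chi_{\rm in},\,u\mathsf Lu^{-1}\psi^-),$$
which again depends only on differences of $b$. Finally integrate the single scale covariance $g_{\rm out}-\chi_0/D$, which conserves each chirality, and apply $\mathcal S_0$. This gives (21) and the stated cluster expansions. For $A=b=0$, the factor $\chi_{\rm in}$ on the external legs is absorbed by $\mathcal S_0$, so $U_0=V_0$.

For $\lambda=0$, to first order and at zero momentum, $w$ contributes $i\omega(\partial_0b-i\omega v_s\partial_1b)$ and $B(A)$ contributes $-A_0+i\omega v_sA_1$. Their sum is (22). ∎

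## Appendix C. Proof of Lemma 3.2

For large $\gamma$, $T_n$ maps the cone $\|x\|\le3C_*|\mathsf p_nx|$ into the corresponding cone of $\mathcal B_{n+1}$. On this cone, $|\mathsf p_{n+1}T_nx-\mathsf p_nx|\le\frac12|\mathsf p_nx|$. Hence $\|\Psi_n\mathsf Z_n^{-1}\|\le3C_*$ and $\|\mathsf Z_n\mathsf Z_{n+1}^{-1}\|\le2$.

Write $x_n=\Psi_nc_n+y_n$ with $\mathsf p_ny_n=0$, so that $c_n=\mathsf Z_n^{-1}\mathsf p_nx_n$. Put $\epsilon_n=x_{n+1}-T_nx_n$. Then
$$y_{n+1}=(1-\Psi_{n+1}\mathsf Z_{n+1}^{-1}\mathsf p_{n+1})(T_ny_n+\epsilon_n),\qquad\mathsf Z_{n+1}(c_{n+1}-c_n)=\mathsf p_{n+1}(T_ny_n+\epsilon_n).$$
Since $\|T_ny_n\|\le C_*\|y_n\|/\gamma$, the first equation gives $y_n=O(\gamma^{-\vartheta n})$. The second then shows that $c_n$ converges to a limit $c$, with
$$|\mathsf Z_n(c-c_n)|\le C\sum_{k\ge n}2^{k+1-n}\gamma^{-\vartheta k}=O(\gamma^{-\vartheta n}).$$
This gives both formulas. Uniqueness follows from $\|\mathsf Z_n^{-1}\|\le C2^n$. ∎

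## References

1. A. Luther, I. Peschel, Phys. Rev. B 12 (1975) 3908.
2. F. D. M. Haldane, Phys. Rev. Lett. 45 (1980) 1358; 47 (1981) 1840.
3. G. Benfatto, V. Mastropietro, *Universality relations in non-solvable quantum spin chains*, arXiv:0907.2837.
4. G. Benfatto, V. Mastropietro, *Drude weight in non solvable quantum spin chains*, arXiv:1012.0403.
5. V. Mastropietro, M. Porta, *Canonical Drude weight for non-integrable quantum spin chains*, arXiv:1710.11621.
6. G. Benfatto, P. Falco, V. Mastropietro, *Universality of one-dimensional Fermi systems, I and II*, arXiv:1303.3681, 1303.3684.
7. M. Porta, G. Scola, H. P. Singh, *Large scale dynamical response of interacting 1d Fermi systems*, arXiv:2509.08665.
8. B. M. McCoy, Phys. Rev. 173 (1968) 531; A. A. Ovchinnikov, Phys. Lett. A 366 (2007) 357.
9. P. Deift, A. Its, I. Krasovsky, Ann. of Math. 174 (2011) 1243.
10. N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov, V. Terras, J. Stat. Mech. (2009) P04003; (2011) P12010.
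11. K. Ryan, *The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop weight 2*, arXiv:2608.21306.
12. J. Dubédat, J. Amer. Math. Soc. 28 (2015) 1063.
13. A. Giuliani, V. Mastropietro, F. Toninelli, Ann. Inst. H. Poincaré Probab. Statist. 53 (2017) 98.
14. G. Benfatto, V. Mastropietro, Rev. Math. Phys. 13 (2001) 1323.
15. G. Benfatto, V. Mastropietro, Comm. Math. Phys. 258 (2005) 609.
16. P. Calabrese, M. Mintchev, Phys. Rev. B 75 (2007) 233104.
17. M. Yamanaka, M. Oshikawa, I. Affleck, Phys. Rev. Lett. 79 (1997) 1110.
18. R. Roskies, F. Schaposnik, Phys. Rev. D 23 (1981) 558.
19. A. Giuliani, V. Mastropietro, S. Rychkov, JHEP 01 (2021) 026.
20. W. de Siqueira Pedra, M. Salmhofer, Comm. Math. Phys. 282 (2008) 797.
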